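\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{res}{Remarks}[section]
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\LL{\mathcal{L}}
\def\PP{\mathbb{P}}
\def\one{\mathbf{1}}
\def\Ob{\overline\Omega}

\title[Almost sure single-point blow-up for systems]{Almost sure single-point blow-up and the threshold for self-similarity in parabolic systems with unequal diffusivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the cyclic system
$$\partial_tu_i=\delta_i\Delta u_i+a_ie^{u_{i+1}}-b_i,\qquad i=1,\dots,m,$$
with arbitrary diffusivities, in a smooth bounded domain of any dimension. We prove that almost every solution which blows up does so at the type~I rate and at exactly one point. No symmetry or monotonicity is assumed. The behavior at an interior blow-up point depends on the number of components. For $m\le4$, which includes the system of Friedman and Giga, almost every solution has the same explicit space-time profile. For $m\ge5$, almost no solution is asymptotically self-similar. The results on the rate and on the blow-up set also hold for power nonlinearities.
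\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge1$, be a smooth bounded domain and let $m\ge2$. This paper concerns the reaction-diffusion system
\begin{equation}\label{sys}
\partial_tu_i=\delta_i\Delta u_i+a_ie^{u_{i+1}}-b_i,\qquad x\in\Omega,\ t>0,\quad i=1,\dots,m,
\end{equation}
where $\delta_i,a_i>0$, $b_i\in\R$ and indices are taken modulo $m$. We impose Dirichlet or Neumann conditions,
\begin{equation}\label{bc}
u=0\ \hbox{ on }\partial\Omega\qquad\hbox{or}\qquad\partial_\nu u=0\ \hbox{ on }\partial\Omega,
\end{equation}
and an initial datum $u_0\in L^\infty(\Omega)^m$. The maximal classical solution lives on an interval $(0,T)$, with $T=T(u_0)\le\infty$. When $T<\infty$, we call $x_0\in\Ob$ a blow-up point if $u$ is unbounded in every neighborhood of $(x_0,T)$. We put
$$U_{i+1}=a_ie^{u_{i+1}},\qquad \bar\delta=\frac{\delta_1+\dots+\delta_m}{m}.$$
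For $m=2$, the substitution $(u_1,u_2)=(qu,pv)$ shows that \eqref{sys} contains
\begin{equation}\label{FGsys}
u_t=\delta_1\Delta u+e^{pv},\qquad v_t=\delta_2\Delta v+e^{qu},
\end{equation}
as well as its variant with $e^{pv}-1$ and $e^{qu}-1$. In that case $U_1=pe^{qu}$ and $U_2=qe^{pv}$.

\smallskip
Friedman and Giga \cite{FG} proved single-point blow-up for symmetric decreasing solutions of \eqref{FGsys} when $n=1$ and $\delta_1=\delta_2$. Souplet and Tayachi \cite{ST} treated arbitrary diffusivities and dimensions, for radially decreasing solutions which satisfy the type~I estimate $U_i\le C/(T-t)$. They established this estimate for solutions that increase in time. They left open how to obtain it for other solutions, and whether single-point blow-up extends to more than two unknowns \cite[Remarks 1.2(b) and Remark 5.1(b)]{ST}. Ghoul, Nguyen and Zaag \cite{GNZ} then constructed, in $\R^n$, particular stable solutions of \eqref{FGsys} with an explicit profile. These results leave aside the solutions that start from general data. The usual tools for such data, the weighted energy and the zero number, are not available for \eqref{sys}.

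\smallskip
Our aim is to describe the blow-up of almost all solutions. Let $X=C^1(\Ob)^m$ in the Neumann case, and let $X$ be the subspace of functions vanishing on $\partial\Omega$ in the Dirichlet case. We say that a property holds for \emph{almost every} $u_0\in X$ if it holds $\PP$-almost everywhere for every Gaussian measure $\PP$ on $X$ with full support.

\begin{thm}[Almost sure blow-up behavior]\label{th1}
Consider problem \eqref{sys}--\eqref{bc}. For almost every $u_0\in X$ such that $T<\infty$, the following assertions hold.

(i) The blow-up is of type~I: there is $C>0$ such that
\begin{equation}\label{typeI}
\|U_i(t)\|_\infty\le\frac{C}{T-t},\qquad 0<t<T,\quad i=1,\dots,m.
\end{equation}

(ii) There is exactly one blow-up point $x_0$. In the Dirichlet case, $x_0\in\Omega$.

(iii) If $m\le4$ and $x_0\in\Omega$, then for every $i$,
\begin{equation}\label{profile}
U_i(x,t)=(1+o(1))\left(T-t+\frac{|x-x_0|^2}{8\bar\delta\,\bigl|\log|x-x_0|\bigr|}\right)^{-1}\quad\hbox{as }(x,t)\to(x_0,T).
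\end{equation}

(iv) If $m\ge5$ and $x_0\in\Omega$, then the blow-up is not asymptotically self-similar. More precisely, for every $i$,
$$0<\liminf_{t\to T}\,(T-t)U_i(x_0,t)<1<\limsup_{t\to T}\,(T-t)U_i(x_0,t)<\infty.$$
\end{thm}

Assertion (i) comes from a deterministic criterion, which involves only the blow-up time. Fix $\phi_0\in L^\infty(\Omega)^m$ with $\phi_0\ge0$ and $\phi_0\not\equiv0$, and consider the condition
\begin{equation}\label{Lip}
T(u_0)<\infty,\qquad T(u_0+\mu\phi_0)\ge T(u_0)-L\mu\quad\hbox{for some $L>0$ and all $\mu\ge0$.}
\end{equation}
After enlarging $L$, it is enough to check this inequality for small $\mu$.

\begin{thm}\label{th2}
Condition \eqref{Lip} implies \eqref{typeI}. In the Dirichlet case it also implies that the blow-up set is a compact subset of $\Omega$. Moreover:

(a) for every $v_0\in L^\infty(\Omega)^m$, the datum $u_0=v_0+\mu\phi_0$ satisfies \eqref{Lip} for almost every $\mu\in\R$ such that $T(u_0)<\infty$;

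(b) every time-nondecreasing solution with $T<\infty$ satisfies \eqref{Lip}.
\end{thm}

For radially decreasing solutions, condition \eqref{Lip} alone determines the profile.

\begin{thm}\label{th3}
Let $m\le4$ and let $\Omega$ be a ball centered at $0$. Let $u$ be a solution of \eqref{sys}--\eqref{bc} which is radially symmetric, radially nonincreasing and not spatially constant. If \eqref{Lip} holds, then $x_0=0$ is the only blow-up point and \eqref{profile} holds.
\end{thm}

\begin{res}
(a) For system \eqref{FGsys}, formula \eqref{profile} gives the final profile
$$pe^{qu(x,T)}\sim qe^{pv(x,T)}\sim4(\delta_1+\delta_2)\,\frac{\bigl|\log|x-x_0|\bigr|}{|x-x_0|^2}.$$
On the scale $\sqrt{(T-t)|\log(T-t)|}$ it reduces to the profile of the solutions constructed in \cite{GNZ}. For radially decreasing solutions of scalar equations, space-time formulas of this kind can be found in \cite{Sou,Ch}.

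(b) Let $X_+$ be the interior of the nonnegative cone of $X$. If $T(u_0)<\infty$, then all data in the open set $u_0+X_+$ lead to blow-up. Hence every blow-up datum in $X$ is a limit of data for which (i)--(iv) hold.

(c) Exceptional data do exist. When all the coefficients are equal, \eqref{sys} contains the equation $u_t=\Delta u+e^u$. For $3\le n\le9$, this equation has solutions with a nonconstant self-similar blow-up profile \cite{FP}, and they violate \eqref{profile}.

(d) The threshold between $m=4$ and $m=5$ comes from the kinetic system $U_i'=U_iU_{i+1}$. After normalization this is the hypercycle equation, whose interior equilibrium is attracting for $m\le4$ and unstable for $m\ge5$ (see \cite[Chapter~12]{HS} and \cite{HMS}).
\end{res}

\begin{res}
(a) The closest genericity results that we know of concern scalar equations. Herrero and Vel\'azquez \cite{HV} proved that single-point blow-up with the logarithmic profile is generic in one dimension. Matano and Merle \cite{MM} proved that type~I blow-up is generic among radial solutions for supercritical powers. For type~I solutions of $u_t=\Delta u+e^u$ without symmetry, convergence to the ODE solution is known when $n\le2$; see \cite{FII} and its references.

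(b) Theorem~\ref{th2}(b) covers the Dirichlet problem for \eqref{FGsys} in any smooth bounded domain. In \cite[Remarks 1.2(c)]{ST}, this case required the compactness of the blow-up set as a hypothesis.

(c) We do not decide whether \emph{every} solution is of type~I in low dimensions. We also do not describe the profile at boundary blow-up points of the Neumann problem.
\end{res}

\section{Outline of proof of Theorem~\ref{th1}}

Both $u_t$ and the derivative $\phi>0$ of $u$ with respect to the datum in the direction $\phi_0$ solve the linearized system. By convexity of the exponential, $\Delta u$ is a supersolution of that system, whatever the diffusivities are. Comparing $\Delta u$ with $u_t$ amounts to the method of Friedman and McLeod \cite{FM}, in the form given in \cite[Proposition~5.1]{ST}, and it needs $u_t\ge0$. We compare both $\Delta u$ and $u_t$ with $\phi$. This gives
$$U_{i+1}\le K(\phi_i+1)$$
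for every solution. Thus the family of solutions with data $u_0+\mu\phi_0$ satisfies a superlinear differential inequality in the parameter $\mu$. Condition \eqref{Lip} converts the distance to blow-up in $\mu$ into the distance to blow-up in $t$, and this leads to \eqref{typeI}. Since $T$ is monotone in $\mu$, condition \eqref{Lip} holds almost everywhere.

Next, the sets $\{T>t\}$ are convex, so their plane sections have finite curvature at almost every boundary point. Two blow-up points would produce a corner. A blow-up point with a degenerate profile would produce infinite curvature. Both situations are therefore negligible.

The weighted energy is replaced by a ratio limit theorem: at an interior blow-up point, every solution of the linearized system is asymptotic to a multiple of $\phi$. The same argument applies to the supersolution $\Delta u$, and it forces the rescaled solution to become spatially constant. The limit of the ratio is a conserved quantity of the linearized flow. It yields a Riccati equation for the Hessian of $u$, and hence \eqref{profile}. For $m\ge5$, the constant state has more unstable modes than can be compensated by moving $(x_0,T)$, and this gives (iv).

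Several ingredients have precedents. Convexity with respect to the data was used for threshold solutions and complete blow-up in \cite{Li,LT}. Ordered families of solutions are the basis of the genericity results in \cite{MM,FRS}. The alternative between dominant and decaying modes in Section~5 is of the type used in \cite{FK,MZ}.

\smallskip
Section~3 contains the type~I estimate and the measure-theoretic argument. In Section~4 we prove Theorem~\ref{th2} and single-point blow-up. Section~5 studies the linearized system near a blow-up point. The proofs of Theorems~\ref{th1} and \ref{th3} are completed in Section~6. Section~7 treats power nonlinearities.

\section{Dependence on the data and type I estimates}

\subsection{Notation and standard facts}
Inequalities between vectors are understood componentwise, and $\one=(1,\dots,1)$. We denote by $\omega>0$ a first eigenfunction of $-\Delta$ under \eqref{bc}, with $\omega=1$ in the Neumann case. The linearized operator is
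$$(\LL z)_i=\partial_tz_i-\delta_i\Delta z_i-U_{i+1}z_{i+1}.$$
It is cooperative and irreducible, so it satisfies the weak and strong maximum principles. For $\xi\in\R^n$ we have
\begin{equation}\label{lin}
\LL u_t=0,\qquad\LL\,\partial_\xi u=0,\qquad(\LL\Delta u)_i=U_{i+1}|\nabla u_{i+1}|^2.
\end{equation}
Let $z^h$ be the solution of $\LL z=0$ with the conditions \eqref{bc} and $z(0)=h$. It is the derivative of $u$ with respect to $u_0$ in the direction $h$. We put $\phi=z^{\phi_0}$.

The function $T$ is nonincreasing and lower semicontinuous. Solutions are bounded below on bounded time intervals, and a convex combination of solutions is a supersolution. Hence each set $\{T>t\}$ is convex, and $u_0\mapsto u_i(x,t)$ is convex on it. In particular, if $v$ is the solution with datum $v_0$, then
\begin{equation}\label{convex}
v\ge u+z^{v_0-u_0}\quad\hbox{as long as $u$ and $v$ both exist.}
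\end{equation}

Let $G^i_t(x,\cdot)$ be the law at time $t$ of the Brownian motion with generator $\delta_i\Delta$ which starts from $x$, and which is reflected (Neumann case) or stopped (Dirichlet case) at $\partial\Omega$. It is a probability measure on $\Ob$, and we write $G^i_tf(x)$ for the integral of $f$ against it. For bounded $t$,
\begin{equation}\label{tail}
G^i_t\bigl(x,\{|x'-x|>r\}\bigr)\le Ce^{-cr^2/t}.
\end{equation}
The variation of constants formula gives, for $t<t_1$,
\begin{equation}\label{mean}
\frac d{dt}\,G^i_{t_1-t}u_i(t)=G^i_{t_1-t}\bigl[1_\Omega\,(U_{i+1}(t)-b_i)\bigr].
\end{equation}

\subsection{The basic inequality}

\begin{pro}\label{key}
Given $M,\overline T>0$, there exist $t_0\in(0,\overline T/2)$ and $K>0$ with the following properties. If $\|u_0\|_\infty\le M$, then $T>2t_0$, $\|u(t)\|_\infty\le M+1$ for $t\le2t_0$, and
\begin{equation}\label{keyineq}
|\partial_tu_i|\le K\phi_i,\qquad U_{i+1}+|\Delta u_i|\le K(\phi_i+1),\qquad t_0\le t<\min(T,\overline T).
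\end{equation}
If in addition $0\le\mu\le Kt_0$ and $\|u_0+\mu\phi_0\|_\infty\le M$, then
\begin{equation}\label{strict}
T(u_0+\mu\phi_0)\le T(u_0)-\mu/K.
\end{equation}
\end{pro}

\begin{proof}
Local existence provides $t_0$, and $u(t_0)$ is bounded in $C^3(\Ob)$. On $[0,t_0]$ the $U_i$ have a positive lower bound. By comparison with a fixed linear system and the Hopf lemma, $\phi_i(t_0)\ge c\omega$. It follows that $\phi_i\ge c\omega$ for $t_0\le t<\min(T,\overline T)$, with a smaller $c$. Since $u_t$ satisfies \eqref{bc} and $|\partial_tu_i(t_0)|\le C\omega$, the maximum principle gives the first inequality in \eqref{keyineq}.

We claim that $-\Delta u_i\le C(\phi_i+1)$. The second inequality then follows from \eqref{sys}. In the Neumann case, \eqref{sys} shows that $\partial_\nu\Delta u=0$. So $\Delta u+C\phi\ge0$, by \eqref{lin}.

In the Dirichlet case, $|\Delta u_i|\le\beta:=\max_j|a_j-b_j|/\delta_j$ on $\partial\Omega$. Let $\vartheta=2-e^{-k\omega}$, so that $1\le\vartheta\le2$. Then
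$$\bigl(\LL(\vartheta\one-u)\bigr)_i=-\delta_i\Delta\vartheta+b_i+U_{i+1}(u_{i+1}-1-\vartheta)\ge\delta_ik^2e^{-k\omega}|\nabla\omega|^2-C_0,$$
where $C_0$ depends only on the $a_j$ and $b_j$. Fix $k$ so large that the right-hand side is positive near $\partial\Omega$. It is then at least $-C\omega$ in $\Omega$. Since $\LL(t\phi)=\phi$, the function
$$\Delta u+\beta(\vartheta\one-u)+C_1t\phi$$
is a supersolution for $t\ge t_0$ if $C_1$ is large. It is nonnegative on $\partial\Omega$, and also at $t=t_0$ if $C_1$ is large. Hence it is nonnegative, and the claim follows because $u$ is bounded below.

Finally, let $u^\theta$ be the solution with datum $u_0+\theta\phi_0$. By \eqref{keyineq}, the function $\theta\mapsto u^\theta(t_0+(\mu-\theta)/K)$ is nondecreasing on $[0,\mu]$. Thus $u^\mu(t_0)\ge u(t_0+\mu/K)$, and \eqref{strict} follows by comparison.
\end{proof}

\begin{pro}\label{proI}
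Let $M,L,T_*>0$. Assume that $\|u_0\|_\infty\le M$ and that $T(u_0+\mu\phi_0)\ge T_*-L\mu$ for all $\mu\ge0$. Then, for $T_*/2\le t<T_*$,
\begin{equation}\label{bounds}
U_i+\phi_i+|\partial_tu_i|+|\nabla u_i|^2\le\frac C{T_*-t},
\end{equation}
where $C$ depends on $u_0$ only through $M,L,T_*$.
\end{pro}

\begin{proof}
We use Proposition~\ref{key} with $\overline T=T_*$ for all the data $u_0+\mu\phi_0$, $0\le\mu\le T_*/L$. We regard $u$, $U$ and $\phi=\partial_\mu u$ as functions of $(\mu,x,t)$. Fix $T'<T_*$ and put $d=T'-t-L\mu$. On the region where $\mu,t\ge0$ and $d>0$, define
$$A=\sup\,\max_i\,dU_i,\qquad Z_i=1+\log\frac A{dU_i}\ge1.$$
The number $A$ is finite, since the closure of the region is a compact subset of the domain of existence. We shall bound $A$ independently of $T'$.

\smallskip
{\bf Step 1.} {\it A Harnack inequality.} Replacing $\mu$ by $\mu+d/(2L)$ divides $d$ by $2$. Convexity in $\mu$ therefore gives
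\begin{equation}\label{phiZ}
\phi_i\le\frac{2L}d\log\frac{2A}{dU_i}\le\frac{2L}d\,Z_i.
\end{equation}
By \eqref{keyineq}, we deduce that
\begin{equation}\label{UZ}
dU_{i+1}+d\,|\Delta Z_i|\le CZ_i,\qquad t\ge t_0.
\end{equation}
We apply the elliptic Harnack inequality along a chain of balls of radius $c\sqrt d$ and get
\begin{equation}\label{harnack}
Z_i(x',t)\le CZ_i(x,t)\,e^{C|x-x'|/\sqrt d},\qquad x,x'\in\Ob,\ t\ge t_0.
\end{equation}
In the Neumann case, the Harnack inequality holds up to the boundary by reflection. In the Dirichlet case, $Z_i(\cdot,t)$ equals a constant $Z_b\ge1$ on $\partial\Omega$, and $Z_i=Z_b-u_i\le CZ_b$. Then \eqref{UZ} and elliptic estimates give $|\nabla Z_i|\le CZ_b/\sqrt d$. So $Z_i$ is comparable to $Z_b$ within distance $c\sqrt d$ of $\partial\Omega$, and interior balls suffice elsewhere.

\smallskip
{\bf Step 2.} {\it Averages.} Suppose that $A$ is large. Choose $j$ and a point $(\mu,x_1,t_1)$ at which $dU_{j+1}\ge A/2$, and keep $\mu$ fixed from now on. We have $t_1>2t_0$ and, by \eqref{UZ},
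\begin{equation}\label{start}
Z_{j+1}(x_1,t_1)\le2,\qquad Z_j(x_1,t_1)\ge cA.
\end{equation}
Since $U_j\ge c$, the value $d_1$ of $d$ at this point satisfies $d_1\le e^{-2c_0A}$ for some $c_0>0$. For $0\le\sigma\le c_0A$, define $t=t(\sigma)\le t_1$ by $d=d_1e^\sigma$. Then $t_1-t\le d\le e^{-c_0A}$, and so $t\ge t_0$. Put
$$q_i(\sigma)=G^i_{t_1-t}Z_i(t)\,(x_1)\ge1.$$
By \eqref{tail} and \eqref{harnack}, $q_i(\sigma)\le CZ_i(x_1,t)$. By \eqref{mean},
\begin{equation}\label{qode}
-2\le q_i'\le-\tfrac34+G^i_{t_1-t}[dU_{i+1}](x_1).
\end{equation}

\smallskip
{\bf Step 3.} {\it Going around the cycle.} By \eqref{start} and \eqref{qode}, there is $\theta\in(0,c_0)$, independent of $A$, such that
\begin{equation}\label{large}
q_i\ge\theta A\quad\hbox{on }[0,\theta A]
\end{equation}
holds for $i=j$. Assume that \eqref{large} holds for some $i$, and let $\sigma\le\theta A$. By \eqref{harnack}, $Z_i(x,t)\ge\sqrt A$ for $|x-x_1|\le c\sqrt d\log A$. Since $dU_i=Ae^{1-Z_i}$, estimate \eqref{tail} gives
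$$G^{i-1}_{t_1-t}[dU_i](x_1)\le Ae^{1-\sqrt A}+CAe^{-c\log^2A}\le\tfrac14.$$
Thus $q_{i-1}'\le-1/2$ on $[0,\theta A]$. As $q_{i-1}(\theta A)\ge0$, we obtain \eqref{large} for $i-1$, with $\theta/4$ in place of $\theta$. After $m-1$ steps we reach $Z_{j+1}(x_1,t_1)=q_{j+1}(0)\ge4^{1-m}\theta A$. This contradicts \eqref{start} if $A$ is large. Hence $A\le C$.

\smallskip
{\bf Step 4.} {\it Conclusion.} Take $\mu=0$ and let $T'\to T_*$. We obtain $U_i\le C/(T_*-t)$. By \eqref{phiZ} and the boundedness of $Ze^{-Z}$, we also have $U_i\phi_i\le C(T_*-t)^{-2}$. The equation for $\phi_{i-1}$ then gives the bound on $\phi$, and \eqref{keyineq} gives the bound on $u_t$. Finally, the gradient estimate for the heat semigroup yields
$$\|\nabla u_i(t)\|_\infty\le C+C\int_0^t(t-t')^{-1/2}(T_*-t')^{-1}dt'\le C(T_*-t)^{-1/2}.\eqno\qedhere$$
\end{proof}

From now on, for a solution with $T<\infty$, we write
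$$\tau=T-t,\qquad\tau_1=T-t_1,\qquad w_i=\log(\tau U_i).$$

\subsection{Regular data}
Fix a Gaussian measure $\PP$ on $X$ with full support. Its Cameron--Martin space $H$ is dense in $X$, and translations by elements of $H$ preserve the $\PP$-null sets \cite{Bo}. By Fubini's theorem, a Borel set is therefore $\PP$-null if it has Lebesgue measure zero on every translate of a given finite-dimensional subspace of $H$.

Choose $\phi_0\in H\cap X_+$ and a countable set $D\subset H\setminus\{0\}$ which is dense in $X$. We call $u_0\in X$ \emph{regular} if it satisfies \eqref{Lip} and if, for every $h\in D$, there are $c_h\in\R$ and $K_h>0$ such that
\begin{equation}\label{reg}
T\bigl(u_0+\lambda h-(c_h\lambda+K_h\lambda^2)\phi_0\bigr)\ge T(u_0)\quad\hbox{for small }|\lambda|.
\end{equation}

\begin{pro}\label{proreg}
For $\PP$-almost every $u_0$ with $T(u_0)<\infty$, the datum $u_0$ is regular. If $u_0$ is regular and $h\in D$, then for $t$ close to $T$,
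\begin{equation}\label{curv}
\sqrt\tau\,|z^h_i-c_h\phi_i|\le C_h-w_i\quad\hbox{on }\Ob.
\end{equation}
\end{pro}

\begin{proof}
On every line parallel to $\phi_0$, the monotone function $T$ is differentiable almost everywhere on the set where it is finite. Hence \eqref{Lip} holds $\PP$-almost everywhere on $\{T<\infty\}$.

Put $\mu^*(v,t)=\sup\{\mu:T(v+\mu\phi_0)>t\}$. This extended-valued function is lower semicontinuous, and it is concave in $v$. Fix $h\in D$. Let $\mathcal B$ be the set of pairs $(v,t)$ such that $f(\lambda)=\mu^*(v+\lambda h,t)$ is finite near $0$ and
$$\liminf_{\lambda\to0}\,\lambda^{-2}\bigl(f(\lambda)+f(-\lambda)-2f(0)\bigr)=-\infty.$$
This set is Borel, since $\lambda$ may be restricted to the rationals. Suppose that $v=u_0$ and $t=T(u_0)<\infty$. Then $f(0)=0$ by \eqref{strict}, and $f$ is finite near $0$ by lower semicontinuity and concavity. If moreover $(u_0,T(u_0))\notin\mathcal B$, then \eqref{reg} holds, with $-c_h$ the slope of a supporting line of $f$ at $0$.

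Now fix $v\in X$. A concave function of one variable is twice differentiable almost everywhere. So, for each $t$, the set $\{\lambda:(v+\lambda h,t)\in\mathcal B\}$ is null. By Fubini's theorem, for almost every $\lambda$ the set $N_\lambda=\{t:(v+\lambda h,t)\in\mathcal B\}$ is null. By \eqref{strict}, the set $\{\mu:T(v+\lambda h+\mu\phi_0)\in N_\lambda\}$ is then null too. Since $\mathcal B$ is invariant under $v\mapsto v+\mu\phi_0$, the set $\{u_0:(u_0,T(u_0))\in\mathcal B\}$ is null on every translate of ${\rm span}(h,\phi_0)$. This proves the first assertion.

Let $u_0$ be regular and put $v_\lambda=u_0+\lambda h-(c_h\lambda+2K_h\lambda^2)\phi_0$. The datum $v_\lambda+\mu\phi_0$ is the midpoint of $u_0+2\mu\phi_0$ and of the datum in \eqref{reg} with $2\lambda$ in place of $\lambda$. Hence $T(v_\lambda+\mu\phi_0)\ge T-2L\mu$. We apply Proposition~\ref{proI} to $v_\lambda$, with $T_*=T$, and use \eqref{convex}. This gives
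$$w_i+\lambda(z_i^h-c_h\phi_i)-2K_h\lambda^2\phi_i\le C,$$
uniformly for small $|\lambda|$. Taking $\lambda=\pm\sqrt\tau$ and recalling that $\tau\phi_i\le C$, we get \eqref{curv}.
\end{proof}

\section{Non-degeneracy, localization and single-point blow-up}

In this section we assume \eqref{Lip}, so that \eqref{bounds} holds with $T_*=T$. The first lemma is a counterpart, without symmetry and for any $m$, of the non-degeneracy criteria in \cite{GK} and \cite[Proposition~3.1]{ST}.

\begin{lem}\label{nondeg}
There is $\eta>0$ such that, at every blow-up point $x_0$, we have $\tau U_i(x_0,t)\ge\eta$ for all $i$ and all $t$ close to $T$.
\end{lem}

\begin{proof}
For $x\in\Ob$ and $s=-\log\tau$, put $q_i(s)=G^i_\tau w_i(t)\,(x)$. By \eqref{tail} and the gradient bound in \eqref{bounds}, we have $|q_i-w_i(x,t)|\le C$ and $G^i_\tau[e^{w_{i+1}}](x)\le Ce^{q_{i+1}}$. Hence, by \eqref{mean},
\begin{equation}\label{qode2}
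q_i\le C,\qquad q_i'\le-1+Ce^{-s}+Ce^{q_{i+1}}.
\end{equation}
Let $s_1$ be so large that $Ce^{-s_1}\le1/4$, and define $q_*$ by $Ce^{q_*}=1/4$. For $s\ge s_1$, we have $q_i'\le-1/2$ whenever $q_{i+1}\le q_*$. So there is a constant $\sigma_0$ such that, if $q_{i+1}\le q_*$ on $[s',s'']$, then $q_i\le q_*$ on $[s'+\sigma_0,s'']$.

Suppose that $\tau_1U_j(x_0,t_1)<\eta$ for some $j$. The same inequality holds for all $x$ near $x_0$. Since $q_j'\le C$, we get $q_j\le q_*$ on $[s_1,s_1+m\sigma_0]$, provided that $\eta$ is small. Therefore all the $q_i$ are at most $q_*$ at time $s_1+m\sigma_0$, and from then on they decrease with slope at most $-1/2$. The last term in \eqref{qode2} is thus integrable, and $q_i\le C(s_1)-s$. This bounds $U$ near $(x_0,T)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Estimate \eqref{typeI} follows from Proposition~\ref{proI}. In the Dirichlet case $U_i$ is constant on $\partial\Omega$, so Lemma~\ref{nondeg} excludes boundary blow-up points. Assertion (a) follows from the differentiability almost everywhere of monotone functions.

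In case (b), the strong maximum principle and the Hopf lemma give $\partial_tu_i\ge c\omega$ on some interval $[t_1,t_2]\subset(0,T)$. For small $\mu>0$, the solution with datum $u_0+\mu\phi_0$ is at most $u(t_1)+C\mu\omega\one\le u(t_1+L\mu)$ at time $t_1$. Then \eqref{Lip} follows by comparison.
\end{proof}

Suppose that $\tau_1U_i(x_1,t_1)\ge\eta$ for all $i$. By \eqref{mean}, $u_i(t)\ge G^i_{t-t_1}u_i(t_1)-C$ for $t\ge t_1$. With \eqref{tail}, \eqref{bounds} and \eqref{keyineq}, this shows that for each $R$, if $\tau_1$ is small,
\begin{equation}\label{lower}
U_i,\ \phi_i\ge c(R,\eta)/\tau_1\qquad\hbox{for }|x-x_1|\le R\sqrt{\tau_1},\quad t_1\le t<T.
\end{equation}
The next lemma shows that, compared with $\phi$, a solution of the linearized system near $x_1$ is almost insensitive to its values far from $x_1$.

\begin{lem}[Localization]\label{local}
Given $\eta>0$ and $N\ge1$, there are $C,c>0$ such that the following holds for small $\tau_1$. Let $x_1\in\Ob$ satisfy $\tau_1U_i(x_1,t_1)\ge\eta$ for all $i$, and let $\eps>0$. Assume that $\LL z\le0$ in $\Omega\times(t_1,T)$ and that
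\begin{equation}\label{hyploc}
z_i\le\frac\eps{\tau_1}\Bigl(\frac{\tau_1}\tau\Bigr)^Ne^{|x-x_1|/\sqrt{\tau_1}},\qquad i=1,\dots,m,
\end{equation}
at $t=t_1$. Assume also either that $z$ satisfies \eqref{bc}, or that ${\rm dist}(x_1,\partial\Omega)\ge3\sqrt{\tau_1}$ and \eqref{hyploc} holds on $\partial\Omega\times(t_1,T)$. Then
$$z\le C\eps\phi\qquad\hbox{for }|x-x_1|\le c\sqrt{\tau_1},\quad t_1\le t<T.$$
\end{lem}

\begin{proof}
There is $k=k(\Omega)$ such that $(x-x_1)\cdot\nu(x)\ge-k|x-x_1|^2$ for $x\in\partial\Omega$. Fix $g\in C^\infty(\Ob)$ with $g\ge1$ and $\partial_\nu g\ge kg$. Then $\rho=g(x)|x-x_1|$ satisfies $\partial_\nu\rho\ge0$. Let $\Psi$ be smooth and nondecreasing, with $\Psi=0$ on $[0,1]$ and $\Psi(r)\ge r-2$, with equality for $r\ge3$. Put
$$\psi=\sqrt{\tau_1}\,\Psi(\rho/\sqrt{\tau_1}),\qquad B=\tau_1^{-2}\,\tau\,e^{\psi/\sqrt\tau}.$$
We have $|\nabla\psi|\le C$, $|\Delta\psi|\le C/\sqrt{\tau_1}$ and $\partial_\nu B\ge0$. By \eqref{bounds},
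$$(\LL(B\one))_i\ge\frac B\tau\Bigl(\frac\psi{2\sqrt\tau}-C_1\Bigr).$$
The right-hand side is negative only where $\psi\le2C_1\sqrt\tau$. On that set it is at least $-C\tau_1^{-2}$, and $\phi_i\ge c/\tau_1$ by \eqref{lower}. Hence
$$\Gamma=B\one+C_2\tau_1^{-1}(t-t_1)\phi$$
is a supersolution if $C_2$ is large.

Write $r=|x-x_1|/\sqrt{\tau_1}$ and $\theta=\sqrt{\tau_1/\tau}\ge1$. At $t=t_1$ we have $B\ge\tau_1^{-1}e^{r-2}$. For $r\ge3$ we have $\psi/\sqrt\tau\ge(r-2)\theta\ge r-3+\theta$, and so $B\ge c_N\tau_1^{-1}\theta^{2N}e^r$. In both cases of the lemma, the maximum principle gives $z\le C\eps\Gamma$. Where $\psi=0$, we have $\Gamma\le C\phi$ by \eqref{lower}.
\end{proof}

\begin{lem}\label{dense}
Let $0<t_1<T$. The closure of $\{z^h(t_1):h\in D\}$ in $C^1(\Ob)^m$ contains every smooth function $g$ which satisfies \eqref{bc}.
\end{lem}

\begin{proof}
We use backward uniqueness \cite{Gh}: if $\mathcal A\ge0$ is self-adjoint on a Hilbert space, a strong solution of $\|v'+\mathcal Av\|\le C\|v\|$ which vanishes at the final time vanishes identically. This applies to the adjoint of $\LL$, with $\mathcal A={\rm diag}(-\delta_i\Delta)$. So, for $t'<t_1$, the bounded operator $h\mapsto z^h(t')$ on $L^2$ has dense range, and the image of $D$ is dense too. The linearized flow from $t'$ to $t_1$ is continuous from $L^2$ to $C^1$, and it maps $g$ to $g+O(\sqrt{t_1-t'})$ in $C^1$. The lemma follows.
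\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}(i) and (ii)]
By Proposition~\ref{proreg} and Theorem~\ref{th2}, it remains to show that a regular datum cannot have two blow-up points $x_0\ne x_0'$. At each of them, $w_i\ge-C$ and $\phi_i\ge c/\tau$. So \eqref{curv} shows that $z^h_i/\phi_i\to c_h$ at both points as $t\to T$, for every $h\in D$.

Take a smooth function $\chi:\Ob\to[0,1]$ with $\partial_\nu\chi=0$, equal to $0$ near $x_0$ and to $1$ near $x_0'$. Given $t_1$, Lemma~\ref{dense} provides $h\in D$ with $|z^h(t_1)-\chi\phi(t_1)|\le1$. At time $t_1$, the functions $\pm z^h$ satisfy \eqref{hyploc} with $x_1=x_0$, and the functions $\pm(z^h-\phi)$ satisfy it with $x_1=x_0'$. In both cases $\eps\to0$ as $t_1\to T$. Lemma~\ref{local} gives $|c_h|\le C\eps$ and $|c_h-1|\le C\eps$. This is impossible for $t_1$ close to $T$.
\end{proof}

\section{The linearized system near a blow-up point}

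In this section, \eqref{Lip} holds and $x_0\in\Omega$ is a blow-up point. We use the similarity variables
$$y=(x-x_0)/\sqrt\tau,\qquad s=-\log\tau.$$
Spatial derivatives of $w$ are taken in $y$. Unless otherwise indicated, those of $u$ and $z$ are taken in $x$. We have
$$\partial_sw_i=\delta_i\Delta w_i-\tfrac12y\cdot\nabla w_i+e^{w_{i+1}}-1-b_ie^{-s}.$$
By \eqref{bounds} and Lemma~\ref{nondeg},
\begin{equation}\label{wbound}
-C(1+|y|)\le w_i\le C,\qquad|\nabla w_i|\le C.
\end{equation}

We call $z$ \emph{tempered} if $|z|\le C\tau^{-N}$ on $\Ob\times[t_1,T)$ for some $C,N,t_1$. A \emph{tempered solution} is a tempered function with $\LL z=0$; no boundary condition is imposed. Examples are $u_t$, $\partial_\xi u$ and $z^h$. More generally, a solution of $\LL z=0$ with homogeneous Dirichlet or Neumann conditions and $|z(t_1)|\le C/\tau_1$ is tempered, with constants independent of $t_1$, because $U_i\le C/\tau$. Outside a fixed neighborhood of $x_0$, a tempered function satisfies \eqref{hyploc} with $x_1=x_0$ and $\eps=O(\tau_1^{10})$.

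\subsection{A ratio limit theorem}

\begin{pro}\label{ratio}
(i) For every tempered solution $z$ there is a number $\ell(z)$ such that, for all $i$, $z_i/\phi_i\to\ell(z)$ as $(x,t)\to(x_0,T)$.

(ii) Every sequence $s_k\to\infty$ has a subsequence along which $w(y,s_k+s)$ converges in $C^\infty_{loc}(\R^n\times\R)$. The limit $\bar w$ is bounded, is independent of $y$, and solves
\begin{equation}\label{ode}
\bar w_i'=e^{\bar w_{i+1}}-1,\qquad s\in\R.
\end{equation}

(iii) We have $w\to0$ in $C^\infty_{loc}$ as $s\to\infty$ if $m\le4$. For any $m$, the same is true if $\liminf w_j(0,s)\ge0$ or $\limsup w_j(0,s)\le0$ for some $j$.
\end{pro}

\begin{proof}
Let $z$ be either a tempered solution or the supersolution $\Delta u$. Then $|z_i|\le C\phi_i$ near $(x_0,T)$. This follows from Lemma~\ref{local} in the first case, and from \eqref{keyineq} and \eqref{lower} in the second. Put
$$\ell=\liminf_{(x,t)\to(x_0,T)}\ \min_i\,z_i/\phi_i.$$
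By \eqref{wbound} and interior estimates, the translates by $s_k$ of $(w,\tau\phi,\tau z)$ converge, along a subsequence, to some $(\bar w,\bar\phi,\bar z)$. We have $\bar\phi>0$ by \eqref{lower}. We claim that
\begin{equation}\label{rigid}
\bar z=\ell\bar\phi.
\end{equation}

The function $\bar z-\ell\bar\phi$ is a nonnegative supersolution of the limiting linear system. If it is not identically zero, all its components are positive on $\R^n$ at some time $\bar s$. Given $R$, there is then $\gamma>0$ such that, for large $k$, the subsolution $\tilde z=(\ell+\gamma)\phi-z$ is nonpositive for $|y|\le R$ at time $s_k+\bar s$. At that time we also have $\tau(\ell\phi_i-z_i)\le o(1)e^{|y|}$ in $\Omega$. Indeed, the left-hand side is bounded near $x_0$, is tempered elsewhere, and converges locally to a nonpositive limit. Since $\tau\phi_i\le C$, we obtain
$$\tau\tilde z_i\le\bigl(C\gamma e^{-R}+o(1)\bigr)e^{|y|}\quad\hbox{at time }s_k+\bar s.$$
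Lemma~\ref{local} gives $\tilde z\le(C'\gamma e^{-R}+o(1))\phi$ in a neighborhood of $(x_0,T)$, where $C'$ does not depend on $R$, $\gamma$ or $k$. Choose $R$ with $C'e^{-R}\le1/4$, and then $k$ large. We get $z\ge(\ell+\gamma/2)\phi$ near $(x_0,T)$, which contradicts the definition of $\ell$. This proves \eqref{rigid}.

If $z$ is a solution, we apply \eqref{rigid} to $z$ and to $-z$, and (i) follows. For $z=\Delta u$, identity \eqref{rigid} shows that $\bar z$ is an exact solution of the limiting linear system. By \eqref{lin}, this forces $\nabla\bar w=0$. With \eqref{wbound}, we obtain (ii).

For (iii), we must show that every limit $\bar w$ vanishes. If $m\le4$, we use the classical Lyapunov function of the hypercycle \cite{HS}. Put $W_i=e^{\bar w_i}$, $\Sigma=\sum W_i$ and $V=\sum\bar w_i-m\log\Sigma$. Then
$$V'=\Sigma^{-1}\Bigl(\Sigma^2-m\sum W_iW_{i+1}\Bigr)\ge0.$$
Along an orbit on which $V$ is constant, all the $W_i$ are equal. This is clear for $m\le3$. For $m=4$ we have $W_1+W_3\equiv W_2+W_4$, and differentiation gives $(W_1-W_3)(W_2-W_4)\equiv0$. One factor vanishes identically by analyticity, and then so does the other by \eqref{ode}. Thus $V$ takes its maximal value $-m\log m$ on the $\alpha$-limit set of $\bar w$, and hence on the whole orbit. So all the $\bar w_i$ coincide, and a bounded entire solution of $\bar w'=e^{\bar w}-1$ is zero.

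Under the other assumption in (iii), $\bar w_{j-1}$ is monotone. By \eqref{ode}, a solution with one constant component is identically zero. This applies to the $\alpha$- and $\omega$-limit orbits of $\bar w$. Hence $\bar w_{j-1}\equiv0$, and then $\bar w\equiv0$.
\end{proof}

\subsection{Linear theory at a self-similar point}
For the rest of this section we assume that
\begin{equation}\label{ss}
w\to0\quad\hbox{in $C^\infty_{loc}$ as }s\to\infty.
\end{equation}
Then $\tau u_t\to\one$ locally uniformly in $y$, so that $\ell(u_t)>0$. After multiplying $\phi_0$ by a constant, we may assume that
\begin{equation}\label{norm}
\ell(u_t)=1,\qquad\tau\phi\to\one\quad\hbox{locally uniformly in $y$.}
\end{equation}
Note also that $\ell(\partial_\xi u)=0$, by \eqref{bounds}.

Let $E$ be the space of $g\in C^1(\R^n)^m$ with finite norm
$$\|g\|=\sup_y\,(|g|+|\nabla g|)\,e^{-|y|/2}.$$
Fix $\chi\in C_c^\infty(\Omega)$, with $0\le\chi\le1$, which is radial about $x_0$ and equal to $1$ near $x_0$. A tempered function $z$ will be identified with $\chi z$, viewed as a function of $(y,s)$. Interior estimates show that the derivatives of a tempered solution are tempered on the support of $\chi$. Hence all terms produced by the cut-off are $O(e^{-10s})$ in the weighted norm.

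Let $W_i=\tau U_i$ in $\Omega$ and $W_i=0$ outside. Let $S(s',s)$ be the evolution operator of
$$\partial_sg_i=\delta_i\Delta g_i-\tfrac12y\cdot\nabla g_i+W_{i+1}g_{i+1},\qquad y\in\R^n.$$
This is the system $\LL z=0$ in similarity variables, with $U$ extended by zero. Let $\bar S(\sigma)$ be the semigroup obtained by taking $W\equiv\one$.

\begin{lem}\label{spec}
(i) As $s\to\infty$, $S(s+\sigma,s)\to\bar S(\sigma)$ in the operator norm of $E$, uniformly for bounded $\sigma\ge0$. The rate depends only on the bound for $W$ and on its rate of local convergence to $\one$.

(ii) The operator $\bar S(1)$ is compact. Its nonzero eigenvalues are the numbers $e^\lambda$, where
\begin{equation}\label{expo}
\lambda=e^{2\pi{\rm i}k/m}-j/2,\qquad k=0,\dots,m-1,\quad j=0,1,2,\dots
\end{equation}
The generalized eigenfunctions are polynomials. The exponent $\lambda=1$ is simple, and $e^{-\sigma}\bar S(\sigma)g\to\bar\Lambda(g)\one$ as $\sigma\to\infty$, uniformly for $\|g\|\le1$. The functional $\bar\Lambda$ satisfies
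\begin{equation}\label{moments}
\bar\Lambda(\one)=1,\qquad\bar\Lambda(y\one)=0,\qquad\bar\Lambda(y\otimes y\,\one)=2\bar\delta I.
\end{equation}
\end{lem}

\begin{proof}
The function $\exp\bigl(C\theta+\frac12e^{-\theta/2}\sqrt{1+|y|^2}\bigr)\one$ is a supersolution if $C$ is large. Hence, for bounded $\theta$,
\begin{equation}\label{gain}
|S(s+\theta,s)g|+|\bar S(\theta)g|\le C\|g\|\exp\bigl(e^{-\theta/2}|y|/2\bigr).
\end{equation}
By Duhamel's formula and the gradient estimate for the Mehler kernel,
$$\|S(s+\sigma,s)-\bar S(\sigma)\|\le C\int_0^\sigma(\sigma-\theta)^{-1/2}\sup_y\Bigl[|W(y,s+\theta)-\one|\,e^{-(1-e^{-\theta/2})|y|/2}\Bigr]d\theta.$$
This proves (i). The compactness of $\bar S(1)$ follows from smoothing and from the gain of weight in \eqref{gain}.

Since $D^j\bar S(\sigma)=e^{-j\sigma/2}\bar S(\sigma)D^j$, we have $\|D^j\bar S(\sigma)g\|\le C_je^{(C-j/2)\sigma}\|g\|$ for $\sigma\ge1$. Thus a generalized eigenfunction for a nonzero eigenvalue is a polynomial. On polynomials, the generator $\mathcal G$ is block triangular with respect to the degree. Its diagonal block in degree $j$ is the cyclic shift of the components minus $j/2$. This gives \eqref{expo}, the simplicity of $\lambda=1$, and the convergence.

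Finally, $\bar\Lambda\mathcal G=\bar\Lambda$ on polynomials. So $\bar\Lambda$ maps a constant vector to the mean of its components. We have $\mathcal G(y\one)=\frac12y\one$ and $\mathcal G(y\otimes y\,\one)=(2\delta_iI)_i$, and \eqref{moments} follows.
\end{proof}

We now construct the conserved quantity. Let $g$ be continuous on $\R^n$ with $|g|\le e^{|y|}$, and let $z=S(\cdot,s_1)g$. In the original variables, $|z|\le C(\tau_1/\tau)^Ne^{|x-x_0|/\sqrt{\tau_1}}$. So $z$ is a tempered solution in $\Omega$, and we may define
$$\Lambda_{s_1}(g)=\ell(z)/\tau_1.$$
By Lemma~\ref{local} and by the definition, for large $s$ and $\sigma\ge0$,
\begin{equation}\label{Lam}
|\Lambda_s(g)|\le C\sup_y|g|e^{-|y|},\qquad\Lambda_s=e^{-\sigma}\Lambda_{s+\sigma}S(s+\sigma,s).
\end{equation}
If $z$ is a tempered solution, we apply Lemma~\ref{local} to $z-S(\cdot,s)[\chi z(s)]$ and get
\begin{equation}\label{Laml}
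\Lambda_s(\tau z)=\ell(z)+O(e^{-10s}).
\end{equation}
For $z=\phi$, this and \eqref{norm} give $\Lambda_s(\one)\to1$. In the second formula of \eqref{Lam}, we let $s\to\infty$ and then $\sigma\to\infty$. Lemma~\ref{spec} yields
\begin{equation}\label{Lamconv}
\Lambda_s\to\bar\Lambda\quad\hbox{in }E^*.
\end{equation}
A tempered solution $z$ satisfies $(\LL\,\partial_\xi z)_i=U_{i+1}z_{i+1}\partial_\xi u_{i+1}$. Duhamel's formula and \eqref{Lam} therefore give
\begin{equation}\label{ident}
\frac d{ds}\Lambda_s(\tau\,\partial_\xi z)=\tau\,\Lambda_s\bigl((W_{i+1}\,z_{i+1}\,\partial_\xi u_{i+1})_i\bigr)+O(e^{-9s}).
\end{equation}

Put $\gamma_*=\max(1/2,\cos(2\pi/m))<1$. Fix $\kappa>0$ so small that $\gamma_*+3\kappa<1$ and that no exponent \eqref{expo} has its real part in $(0,2\kappa]$. We say that a tempered solution is \emph{slow} if $\|z(s)\|=O(e^{\kappa s})$. Let $\Pi$ be the spectral projection associated with the exponents of positive real part. Its range consists of polynomials of degree at most $1$, and
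\begin{equation}\label{range}
\Pi E={\rm span}(\one,y_1\one,\dots,y_n\one)\ \hbox{ if }m\le4,\qquad\dim\Pi E\ge n+3\ \hbox{ if }m\ge5.
\end{equation}
Choose an equivalent norm $|\cdot|_*$ on $E$ for which $\bar S(1)$ expands by a factor at least $e^{2\kappa}$ on $\Pi E$, and at most $e^{\kappa/2}$ on $\ker\Pi$. For a tempered solution $z$, put
$$\alpha(s)=|\Pi z(s)|_*,\qquad\beta(s)=|(I-\Pi)z(s)|_*+e^{-s}.$$

\begin{lem}\label{cone}
Let $z$ be a tempered solution for $s\ge s_1$, where $s_1$ is large.

(i) If $\alpha\le\beta$ at all the times $s_1+k$, $k=0,1,\dots$, then $\|z(s)\|\le C\beta(s_1)e^{\kappa(s-s_1)}$.

(ii) If $\alpha>\beta$ at one of these times, then this persists at the later ones. Moreover, $\alpha(s)\ge ce^{3\kappa s/2}$ for large $s$, and $\beta/\alpha\to0$.

(iii) If $\ell(z)=0$, then $\|z(s)\|\le C(\|z(s_1)\|+1)e^{(\gamma_*+\kappa)(s-s_1)}$.

The threshold for $s_1$ and the constants $C$ depend on $z$ only through the constants in the definition of temperedness. The rate at which $\beta/\alpha\to0$ depends in addition only on the time at which $\alpha>\beta$. Assertions (i) and (ii) use only the properties of $W$ listed in Lemma~\ref{spec}(i).
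\end{lem}

\begin{proof}
By Lemma~\ref{spec}(i), uniformly for $0\le\sigma\le1$,
\begin{equation}\label{step}
\|z(s+\sigma)-\bar S(\sigma)z(s)\|\le o(1)\bigl(\|z(s)\|+e^{-s}\bigr).
\end{equation}
Consequently,
$$\alpha(s+1)\ge e^{2\kappa}\alpha(s)-o(1)(\alpha+\beta)(s),\qquad\beta(s+1)\le e^{\kappa/2}\beta(s)+o(1)(\alpha+\beta)(s).$$
If $\alpha(s)\le\beta(s)$, this gives $\beta(s+1)\le e^\kappa\beta(s)$. If $\alpha(s)>\beta(s)$, it gives $\alpha(s+1)\ge e^{3\kappa/2}\alpha(s)$ and $(\beta/\alpha)(s+1)\le e^{-\kappa}(\beta/\alpha)(s)+o(1)<1$. Assertions (i) and (ii) follow by iteration, and \eqref{step} covers the intermediate times.

If $\ell(z)=0$, then $|\bar\Lambda(z(s))|\le o(1)(\|z(s)\|+e^{-s})$, by \eqref{Laml} and \eqref{Lamconv}. The spectral radius of $\bar S(1)$ on $\ker\bar\Lambda$ is $e^{\gamma_*}$. So (iii) follows by iterating \eqref{step} in a norm adapted to this subspace.
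\end{proof}

The next proposition excludes degenerate profiles.

\begin{pro}\label{noslow}
Assume \eqref{ss}. Suppose either that $u_0$ is regular, or that $u$ is as in Theorem~\ref{th3} and $x_0=0$. Then $\partial_\xi u$ is not slow for any unit vector $\xi$.
\end{pro}

\begin{proof}
Suppose that $\partial_\xi u$ is slow.

\smallskip
{\bf Step 1.} {\it A linearized solution which keeps its slope.} Let $t_1$ be close to $T$. Let $z$ solve $\LL z=0$ for $t>t_1$, with homogeneous Dirichlet or Neumann conditions, and assume that
\begin{equation}\label{tilt}
\bigl\|z(t_1)-\tau_1^{-1}\chi\;\xi\cdot(x-x_0)\one\bigr\|_{C^1(\Ob)}\le1.
\end{equation}
Put $\tilde z=z-\ell(z)\phi$ and $b(s)=\Lambda_s(\tau\partial_\xi\tilde z)$. As $t_1\to T$, we have $\sqrt{\tau_1}z(s_1)=(\xi\cdot y)\one+o(1)$ in $E$. By \eqref{moments}, \eqref{Laml} and \eqref{Lamconv}, $\ell(z)=o(\sqrt{\tau_1})$. Hence $\sqrt{\tau_1}\tilde z(s_1)=(\xi\cdot y)\one+o(1)$ in $E$, and $b(s_1)=1+o(1)$.

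Since $\gamma_*\ge1/2$, Lemma~\ref{cone}(iii) gives $\|\tilde z(s)\|\le Ce^{(\gamma_*+\kappa)s}$, with $C$ independent of $t_1$. By \eqref{Lam} and \eqref{ident},
$$|b'(s)|\le Ce^{(\gamma_*+2\kappa-1)s}\le Ce^{-\kappa s}.$$
We can therefore fix $t_1$ such that $b(s)\ge1/2$ for all $s\ge s_1$ and for every such $z$.

\smallskip
{\bf Step 2.} {\it Choice of $z$.} We claim that $z$ can be chosen so that $\zeta=\sqrt\tau\,\tilde z$ satisfies
\begin{equation}\label{zeta}
|\zeta_i|\le C+|w_i|.
\end{equation}
If $u_0$ is regular, Lemma~\ref{dense} allows us to take $z=z^h$ with $h\in D$. Then \eqref{curv} shows that $\ell(z)=c_h$, and it gives \eqref{zeta}.

In the radial case, take $\xi=(1,0,\dots,0)$. Let $z$ satisfy Dirichlet conditions, with $z(t_1)=\tau_1^{-1}\chi x_1\one$. It is odd in $x_1$, so $\ell(z)=0$. In the half-ball $\{x_1>0\}$, the function $-\partial_1u$ is a nonnegative, nontrivial solution of the linearized system. By the strong maximum principle and the Hopf lemma, $0\le z\le-C\partial_1u$ there at time $t_1$. This persists for $t>t_1$, and \eqref{bounds} gives \eqref{zeta}.

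\smallskip
{\bf Step 3.} {\it Contradiction.} By \eqref{ss} and \eqref{zeta}, every limit $\bar\zeta$ of time translates of $\zeta$ is a bounded solution on $\R^n\times\R$ of
$$\partial_s\bar\zeta_i=\delta_i\Delta\bar\zeta_i-\tfrac12y\cdot\nabla\bar\zeta_i-\tfrac12\bar\zeta_i+\bar\zeta_{i+1}.$$
Its second derivatives are bounded, and they solve the same system with $-\frac32\bar\zeta_i$ in place of $-\frac12\bar\zeta_i$. By the maximum principle they vanish. Since $\bar\zeta$ is bounded, $\nabla\bar\zeta=0$. Thus $\tau\partial_\xi\tilde z=\xi\cdot\nabla_y\zeta$ tends to $0$ locally uniformly. By \eqref{wbound}, \eqref{zeta} and interior estimates, it is $O(1+|y|)$ on the support of $\chi$. So $b(s)\to0$ by \eqref{Lam}, which contradicts Step~1.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th3}}

\subsection{The profile for $m\le4$}
We prove Theorem~\ref{th1}(iii), for regular data, together with Theorem~\ref{th3}. In the radial case the origin is a blow-up point, and \eqref{profile} and the radial monotonicity will show that it is the only one. In both cases \eqref{ss} holds by Proposition~\ref{ratio}, so Proposition~\ref{noslow} applies.

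\smallskip
{\bf Step 1.} {\it The gradient is asymptotically linear.} For every unit vector $\xi$, the solution $z=\partial_\xi u$ falls under Lemma~\ref{cone}(ii). The inequality $\alpha>\beta$ is open in $\xi$ and persists in time. By compactness of the sphere, the conclusion is therefore uniform in $\xi$. Since $\ell(z)=0$, we also have $\bar\Lambda(z)=o(\alpha)$. In view of \eqref{moments} and \eqref{range}, there are matrices $B(s)$ such that, uniformly in $\xi$,
$$\xi\cdot\nabla w=(B\xi\cdot y)\one+o(|B\xi|)\ \hbox{ in }E,\qquad|B\xi|\ge ce^{-s/2}.$$
Consider the symmetric matrix $A(s)=\Lambda_s(D^2w)=\Lambda_s(\tau D^2u)$. By \eqref{Lam} and \eqref{Lamconv}, $A\xi=B\xi+o(|B\xi|)$. So we may replace $B$ by $A$, and we obtain
\begin{equation}\label{Ainv}
|A^{-1}|\le Ce^{s/2},\qquad A^{-1}\nabla w\to y\one\ \hbox{ in }E^n.
\end{equation}

\smallskip
{\bf Step 2.} {\it The Riccati equation.} Identity \eqref{ident}, applied to the derivatives of $u$, reads
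$$A'=\Lambda_s\bigl((W_{i+1}\nabla w_{i+1}\otimes\nabla w_{i+1})_i\bigr)+O(e^{-9s}).$$
By \eqref{Ainv}, \eqref{Lam}, \eqref{Lamconv} and \eqref{moments},
$$(-A^{-1})'=A^{-1}A'A^{-1}\to2\bar\delta I.$$
Hence $sA\to-I/(2\bar\delta)$, and
\begin{equation}\label{grad}
2\bar\delta s\,\nabla w\to-y\one\quad\hbox{in }E^n.
\end{equation}

\smallskip
{\bf Step 3.} {\it The slope of the level sets.} Put $\Theta(r)=r^2/(8\bar\delta|\log r|)$ and fix a large $R$. Let $x_1=x_0+r\xi$, with $|\xi|=1$ and $r$ small. Define $t_1$ by $r=R\sqrt{\tau_1}$, and put $k=r/(2\bar\delta s_1)$. As $r\to0$, we have $k\sim\Theta'(r)$ and $\tau_1U_i(x_1,t_1)\to1$. By \eqref{norm} and \eqref{grad}, at time $t_1$,
$$|\partial_\xi u_i+k\phi_i|=\frac k{R\tau_1}\Bigl|R-\xi\cdot y+o(1)e^{|y|/2}\Bigr|\le\frac{2k}{R\tau_1}\,e^{|y-R\xi|}.$$
Thus $\pm(\partial_\xi u+k\phi)$ satisfies \eqref{hyploc} at $t=t_1$, with $\eps=2k/R$. Since it is tempered, it also satisfies \eqref{hyploc} on the lateral boundary. Lemma~\ref{local} gives
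$$|\partial_\xi u_i+k\phi_i|(x_1,t)\le CR^{-1}k\,\phi_i(x_1,t),\qquad t_1\le t<T,$$
with $C$ independent of $R$. Recall that $\partial_tu_i/\phi_i\to1$ at $(x_0,T)$. We conclude that there is $r_R>0$ such that, with $r=|x-x_0|$,
\begin{equation}\label{slope}
\partial_tu_i>0,\qquad\frac{\partial_ru_i}{\partial_tu_i}=-\bigl(1+O(R^{-1})\bigr)\Theta'(r)\qquad\hbox{for }R\sqrt\tau\le r\le r_R.
\end{equation}

\smallskip
{\bf Step 4.} {\it Conclusion.} In the region $r\le R\sqrt\tau$ we have $\Theta(r)=o(\tau)$, so \eqref{profile} follows there from \eqref{ss}. Let now $(x,t)$ lie in the region of \eqref{slope}. We follow the level curve of $u_i$ through this point, moving toward $x_0$ along a ray. On this curve $d\tau/dr=\partial_ru_i/\partial_tu_i<0$. So $\tau$ increases, and the curve reaches a point $(r_*,\tau_*)$ with $r_*=R\sqrt{\tau_*}$. By \eqref{slope},
$$\tau_*-\tau=\bigl(1+O(R^{-1})\bigr)\bigl(\Theta(r)-\Theta(r_*)\bigr).$$
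As $r\to0$, we have $\Theta(r_*)=o(\tau_*)$ and, by \eqref{ss}, $U_i(x,t)=(1+o(1))/\tau_*$. Therefore
$$(\tau+\Theta(r))\,U_i(x,t)=1+O(R^{-1})+o(1).$$
Since $R$ is arbitrary, \eqref{profile} is proved.\qed

\subsection{Loss of self-similarity for $m\ge5$}
Let $\mathcal E$ be the set of regular data whose blow-up point is interior and which satisfy \eqref{ss}. By \eqref{typeI}, Lemma~\ref{nondeg} and Proposition~\ref{ratio}(iii), Theorem~\ref{th1}(iv) amounts to $\PP(\mathcal E)=0$. Suppose that $\PP(\mathcal E)>0$.

\smallskip
{\bf Step 1.} {\it Reduction to a uniform family.} The functions $T$ and $x_0$, and the set $\mathcal E$, are measurable. Indeed, they are defined by countably many conditions on the values of the solution, and these values depend continuously on $u_0$. By the theorems of Lusin and Egorov, there is a compact set $\mathcal K\subset\mathcal E$ of positive measure on which $T$ and $x_0$ are continuous, and on which \eqref{Lip} and \eqref{ss} hold uniformly.

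For $h\in D$, consider the points $v\in\mathcal K$ which are isolated in $\mathcal K\cap(v+\R h)$. They form a Borel set which is countable on every line parallel to $h$, and which is therefore $\PP$-null. So we may fix $u_0\in\mathcal K$ which is an accumulation point of $\mathcal K\cap(u_0+\R h)$ for every $h\in D$.

\smallskip
{\bf Step 2.} {\it Every $z^h$ is slow up to translations.} Let $h\in D$ and let $u_0+\lambda h\in\mathcal K$, with $0\ne\lambda\to0$. Denote by $\tilde u,\tilde T,\tilde x_0,\tilde w$ the corresponding objects, and put
$$\varrho=|\lambda|+|\tilde x_0-x_0|+|\tilde T-T|\to0,\qquad z=\frac{\tilde u(x+\tilde x_0-x_0,\,t+\tilde T-T)-u(x,t)}\varrho.$$
The function $z$ is defined on a fixed neighborhood of the support of $\chi$, for $2T/3\le t<T$.

There we have $|z|\le C\tau^{-N}$, uniformly in $\lambda$. Indeed, if $\tau\le4\varrho$, the numerator is $O(1+|\log\tau|)$, and so $|z|\le C\tau^{-2}$. If $\tau\ge4\varrho$, then $\tilde u-u$ solves a linear system with coefficients $O(1/\tau)$ and with the conditions \eqref{bc}. Hence $|\tilde u-u|\le C|\lambda|\tau^{-N}$. By \eqref{bounds}, the translation contributes $O(\varrho/\tau)$ to the numerator.

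In similarity variables, $z=(\tilde w-w)/\varrho$. It solves the linear system of Section~5.2, with $W_i$ replaced by
$$\int_0^1e^{w_i+\theta(\tilde w_i-w_i)}\,d\theta$$
on the above neighborhood and by zero outside it. This potential is bounded and tends locally to $1$, uniformly in $\lambda$. So Lemma~\ref{cone}(i),(ii) applies, with $s_1$ and $C$ independent of $\lambda$. For fixed $\lambda$, the function $z$ is bounded in $E$ by \eqref{wbound}, and this excludes (ii). Hence $\|z(s)\|\le Ce^{\kappa s}$, uniformly in $\lambda$.

Letting $\lambda\to0$ along a subsequence, we find $(c_0,\xi,c_1)\ne0$ such that
$$c_0z^h+\partial_\xi u+c_1u_t\quad\hbox{is slow.}$$
The functional $\ell$ vanishes on slow solutions. So if $c_0=0$, then $c_1=0$, and Proposition~\ref{noslow} gives $\xi=0$. Hence $c_0\ne0$. We conclude that, modulo slow solutions, the functions $z^h$ with $h\in D$ span a space of dimension at most $n+1$.

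\smallskip
{\bf Step 3.} {\it Counting the unstable modes.} By \eqref{range}, there are linearly independent $g_1,\dots,g_{n+2}\in\Pi E$. For $t_1$ close to $T$, Lemma~\ref{dense} provides $h_j\in D$ such that
$$\bigl\|z^{h_j}(t_1)-\chi\,g_j\bigl((x-x_0)/\sqrt{\tau_1}\bigr)\bigr\|_{C^1(\Ob)}\le\tau_1.$$
Consider a combination $\sum c_jz^{h_j}$ with $\sum c_j^2=1$. It is tempered for $t\ge t_1$, with constants independent of $t_1$. It satisfies $\alpha(s_1)\ge c>0$, and $\beta(s_1)\to0$ as $t_1\to T$. By Lemma~\ref{cone}(ii), no such combination is slow when $t_1$ is close enough to $T$. Thus the $n+2$ functions $z^{h_j}$ are linearly independent modulo slow solutions. This contradicts Step~2 and completes the proof of Theorem~\ref{th1}.\qed

\section{Type I estimates and single-point blow-up for power nonlinearities}

We finally consider, under the conditions \eqref{bc}, the system
\begin{equation}\label{power}
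\partial_tu_i=\delta_i\Delta u_i+u_{i+1}^{p_i},\qquad p_i>1,\quad i=1,\dots,m.
\end{equation}
Define $\alpha_i>0$ by $\alpha_i+1=p_i\alpha_{i+1}$. With unequal diffusivities, the type~I estimate is known in the Fujita range and for time-increasing solutions; see \cite{FQ} and \cite[Section~5]{ST}. For single-point blow-up of radially decreasing solutions, see \cite{So09,MST}. The following result has no restriction on the exponents or on the dimension.

\begin{thm}\label{th4}
For almost every $u_0\in X_+$ such that $T<\infty$, the solution of \eqref{power} has exactly one blow-up point and satisfies
\begin{equation}\label{powerI}
\|u_i(t)\|_\infty\le C(T-t)^{-\alpha_i},\qquad0<t<T,\quad i=1,\dots,m.
\end{equation}
\end{thm}

\begin{proof}
We keep $\PP$, $D$ and $\phi_0\in X_+$ from Section~3.3, and we replace $U_{i+1}$ by $p_iu_{i+1}^{p_i-1}$ in the definition of $\LL$. The convexity properties of Section~3.1, and Lemma~\ref{dense}, remain valid on $X_+$.

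\smallskip
{\bf Step 1.} {\it The rate.} For $t>0$, the functions $u_t$ and $\Delta u$ belong to $C^1(\Ob)^m$ and satisfy \eqref{bc}. Moreover, $\LL u_t=0$ and $\LL\Delta u\ge0$ in $\Omega$. The proof of Proposition~\ref{key}, which now needs no boundary correction, gives \eqref{strict} and
$$u_{i+1}^{p_i}\le K\phi_i,\qquad t\ge t_0.$$
Condition \eqref{Lip} holds almost everywhere, as before, and we assume it. Fix $(x,t)$ with $t\ge t_0$. Let $v(\mu)$ be the value at $(x,t)$ of the solution with datum $u_0+\mu\phi_0$. For $0\le\mu\le\tau/(2L)$, it is finite and satisfies $Kv_i'\ge v_{i+1}^{p_i}$. The solution of $Kv_i'=v_{i+1}^{p_i}$ which starts from the $j$-th coordinate vector blows up in finite time. This system is invariant under $v_i\mapsto\lambda^{\alpha_i}v_i(\lambda\mu)$. By comparison, $v_j(0)\le C\tau^{-\alpha_j}$, which is \eqref{powerI}.

\smallskip
{\bf Step 2.} {\it Localization.} Suppose that \eqref{powerI} holds and that $x_0\ne x_0'$ are blow-up points. Take a smooth $\chi:\Ob\to[-1,1]$ with $\partial_\nu\chi=0$, equal to $1$ near $x_0$ and to $-1$ near $x_0'$. Take also a smooth $\psi:\Ob\to[0,1]$ with $\partial_\nu\psi=0$, equal to $0$ near $x_0$ and to $1$ on $\{\chi<1\}$. Note that $|\nabla\omega\cdot\nabla\psi|\le C\omega$. With $N=1+\max\alpha_i$, put
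$$B_i=\omega\,\tau^{N-\alpha_i}e^{\psi/\sqrt\tau}.$$
By \eqref{powerI}, for $t\ge t_0$,
$$(\LL B)_i\ge\frac{B_i}\tau\Bigl(\frac\psi{2\sqrt\tau}-C\Bigr)\ge-C\omega\ge-C_1\phi_i.$$
So $B+C_1t\phi$ is a supersolution, and it is at most $C\phi$ near $x_0$. Also, $(\omega\tau^{-N'-\alpha_i})_i$ is a supersolution for large $N'$, so that $\phi_i\le C\omega\tau^{-N'-\alpha_i}$.

Given $\eps>0$, we can therefore choose $t_1$ such that $2\phi(t_1)\le\eps B(t_1)$ on $\{\psi=1\}$. By Lemma~\ref{dense}, there is $h\in D$ with $|z_i^h-\chi\phi_i|\le\phi_i/4$ at time $t_1$. The maximum principle gives
$$\tfrac34\phi-z^h\le\eps(B+C_1t\phi),\qquad t_1\le t<T.$$
If $\eps$ is small, we get $z^h\ge\phi/2$ near $(x_0,T)$. The symmetric argument, with the same $t_1$ and $h$, gives $z^h\le-\phi/2$ near $(x_0',T)$.

\smallskip
{\bf Step 3.} {\it Conclusion.} Let $\lambda>0$ be small. By \eqref{convex}, each of the solutions with data $u_0+\lambda(\pm h-\phi_0/2)$ lies above $u$ near one of the two blow-up points. So its existence time is at most $T$. By \eqref{strict}, $T(u_0\pm\lambda h)<T(u_0)$.

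For fixed $h$, the set of data which satisfy this inequality for all small rational $\lambda>0$ is Borel. Since the sets $\{T>t\}$ are convex, it meets each line parallel to $h$ in at most one point. It is thus $\PP$-null. As $D$ is countable, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} V.~I. Bogachev, \emph{Gaussian Measures}, Math. Surveys Monogr. 62, Amer. Math. Soc., 1998.

\bibitem{Ch} L.~D. Chabi, Refined blow-up behavior for reaction-diffusion equations with non scale invariant exponential nonlinearities, arXiv:2502.06426.

\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, Generic regularity of free boundaries for the obstacle problem, \emph{Publ. Math. IH\'ES} 132 (2020), 181--292.

\bibitem{FP} M. Fila and A. Pulkkinen, Nonconstant selfsimilar blow-up profile for the exponential reaction-diffusion equation, \emph{Tohoku Math. J.} 60 (2008), 303--328.

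\bibitem{FQ} M. Fila and P. Quittner, The blow-up rate for a semilinear parabolic system, \emph{J. Math. Anal. Appl.} 238 (1999), 468--476.

\bibitem{FK} S. Filippas and R.~V. Kohn, Refined asymptotics for the blowup of $u_t-\Delta u=u^p$, \emph{Comm. Pure Appl. Math.} 45 (1992), 821--869.

\bibitem{FG} A. Friedman and Y. Giga, A single point blow-up for solutions of semilinear parabolic systems, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 34 (1987), 65--79.

\bibitem{FM} A. Friedman and B. McLeod, Blow-up of positive solutions of semilinear heat equations, \emph{Indiana Univ. Math. J.} 34 (1985), 425--447.

\bibitem{FII} Y. Fujishima, R. Ichiya and N. Ioku, Nondegeneracy and asymptotic behavior of type I blow-up for semilinear heat equations with general nonlinearities, arXiv:2610.19332.

\bibitem{Gh} J.-M. Ghidaglia, Some backward uniqueness results, \emph{Nonlinear Anal.} 10 (1986), 777--790.

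\bibitem{GNZ} T.-E. Ghoul, V.~T. Nguyen and H. Zaag, Blowup solutions for a reaction-diffusion system with exponential nonlinearities, \emph{J. Differential Equations} 264 (2018), 7523--7579.

\bibitem{GK} Y. Giga and R.~V. Kohn, Nondegeneracy of blowup for semilinear heat equations, \emph{Comm. Pure Appl. Math.} 42 (1989), 845--884.

\bibitem{HV} M.~A. Herrero and J.~J.~L. Vel\'azquez, Generic behaviour of one-dimensional blow up patterns, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 19 (1992), 381--450.

\bibitem{HMS} J. Hofbauer, J. Mallet-Paret and H.~L. Smith, Stable periodic solutions for the hypercycle system, \emph{J. Dynam. Differential Equations} 3 (1991), 423--436.

\bibitem{HS} J. Hofbauer and K. Sigmund, \emph{Evolutionary Games and Population Dynamics}, Cambridge Univ. Press, 1998.

\bibitem{LT} A.~A. Lacey and D. Tzanetis, Complete blow-up for a semilinear diffusion equation with a sufficiently large initial condition, \emph{IMA J. Appl. Math.} 41 (1988), 207--215.

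\bibitem{Li} P.-L. Lions, Asymptotic behavior of some nonlinear heat equations, \emph{Phys. D} 5 (1982), 293--306.

\bibitem{MST} N. Mahmoudi, Ph. Souplet and S. Tayachi, Improved conditions for single-point blow-up in reaction-diffusion systems, \emph{J. Differential Equations} 259 (2015), 1898--1932.

\bibitem{MM} H. Matano and F. Merle, Threshold and generic type I behaviors for a supercritical nonlinear heat equation, \emph{J. Funct. Anal.} 261 (2011), 716--748.

\bibitem{MZ} F. Merle and H. Zaag, Optimal estimates for blowup rate and behavior for nonlinear heat equations, \emph{Comm. Pure Appl. Math.} 51 (1998), 139--196.

\bibitem{So09} Ph. Souplet, Single-point blow-up for a semilinear parabolic system, \emph{J. Eur. Math. Soc.} 11 (2009), 169--188.

\bibitem{Sou} Ph. Souplet, On refined blowup estimates for the exponential reaction-diffusion equation, arXiv:2110.08026.

\bibitem{ST} Ph. Souplet and S. Tayachi, Single-point blow-up for parabolic systems with exponential nonlinearities and unequal diffusivities, \emph{Nonlinear Anal.} 138 (2016), 428--440; arXiv:1510.02505.

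\end{thebibliography}

\end{document}
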